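# Score Matching under Unknown Truncation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the estimation of a density on $\mathbb R^d$ from observations that are recorded only when they fall in an unknown set $S$. For a Gaussian density, accuracy $\varepsilon$ in total variation is known to be attainable in polynomial time when $S$ is a halfspace or an axis-aligned box. For other natural classes of sets the best known running time is $d^{\mathrm{poly}(1/\varepsilon)}$. We propose estimators that minimize a weighted Fisher divergence, with the weight learned from the same data, and that never estimate $S$ or its probability. When $S$ has constant probability and is defined by polynomial inequalities of total degree $k$, we obtain $d^{O(k)}/\varepsilon^2$ time and samples for every fixed $k$, and show that $d^{\Omega(k)}$ samples are necessary. This covers ellipsoids and intersections of a bounded number of halfspaces, and it extends to log-concave polynomial exponential families and to truncated regression. When $S$ is convex, a Tikhonov-regularized version runs in time $\exp(O(\Gamma^2\log^3(d/\varepsilon)))$, where $\Gamma^2=O(\log m)$ for a polytope with $m$ facets and $\Gamma^2=\sqrt d$ in general.

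## 1. Introduction

Inference from truncated samples is one of the oldest problems in statistics, going back to Galton and Pearson. A point is drawn from a density $q$ on $\mathbb R^d$ and recorded with probability $w(x)\in[0,1]$, so that the observations have density
$$p_0(x)=\frac{w(x)q(x)}{\int wq}.\tag{1}$$
The main case is $w=\mathbf 1_S$ for a set $S$. Given an i.i.d. sample $(X_a)_{a=1}^n$ from $p_0$, the goal is to estimate $q$.

Daskalakis et al. (2018) solved this problem in polynomial time for Gaussian $q$ when membership in $S$ can be queried. They also showed that it cannot be solved when $S$ is unknown and arbitrary. For unknown sets of bounded Gaussian surface area, Kontonis et al. (2019) gave an algorithm with running time $d^{\mathrm{poly}(1/\varepsilon)}$ for diagonal covariances. Diakonikolas et al. (2024) showed that this dependence on $\varepsilon$ is unavoidable for statistical query algorithms on certain non-convex sets whose complexity grows with $1/\varepsilon$.

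Lee et al. (2024) extended the $d^{\mathrm{poly}(1/\varepsilon)}$ bound to all covariances and to other exponential families. They asked whether simple sets admit $\mathrm{poly}(d/\varepsilon)$ time, and proved this for halfspaces and axis-aligned boxes. Liu et al. (2026) obtained the optimal sample size for a halfspace, and Kouridakis et al. (2026) treated regression with the response truncated to a bounded number of intervals. To our knowledge, no polynomial-time algorithm was known for an ellipsoid or for an intersection of two halfspaces. Nor was an exponent smaller than $\mathrm{poly}(1/\varepsilon)$ known for general polytopes or convex sets.

The general algorithms above approximate the indicator of $S$, or a reweighted version of it, to accuracy $\mathrm{poly}(\varepsilon)$. This takes polynomials of degree $\mathrm{poly}(1/\varepsilon)$. It is therefore natural to look for a criterion that involves neither $S$ nor the denominator in (1).

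### 1.1 Score Matching and the Boundary Term

Score matching (Hyvärinen, 2005) fits the derivative of the log-density, which does not depend on the normalizing constant. Sriperumbudur et al. (2017) showed that, for a model that is linear in an unknown function, integration by parts and Tikhonov regularization reduce the fit to a linear system with a controlled error. We follow that approach. Their analysis assumes that the boundary term in the integration by parts vanishes, and this fails under truncation.

The usual remedy is a weight. Let $\partial$ be a directional derivative and $s=\partial\log q$. If $R$ vanishes on the boundary of $S$, then
$$\tfrac12\mathbb E\big[R^2(t-s)^2\big]=\tfrac12\mathbb E[R^2t^2]+\mathbb E[\partial(R^2t)]+\text{const},\tag{2}$$
and the right side can be estimated from data. Such weights were studied by Hyvärinen (2007), Liu et al. (2022), Yu et al. (2022), Fan et al. (2026) and Shetty et al. (2026), always for a known domain. Williams and Liu (2023) require points on its boundary.

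We learn the weight from the data. The condition $\mathbb E[\partial(Rg)+Rs\,g]=0$ for all test functions $g$ is bilinear in $(R,s)$, but it is linear in $R$ and $Q=Rs$. This linearization is known for exact moments. Lasserre and Putinar (2015) recover an algebraic boundary from finitely many moments by Stokes' formula, and Bréhard et al. (2019) do so when the density is the exponential of an unknown polynomial. Both the linearization and the use of multiples of the boundary polynomial as test functions come from that line of work. Those results do not give a sample size, and recovery of the boundary can be arbitrarily ill-conditioned. We show that recovery of the score is well-conditioned regardless, and that the method extends to sets with no algebraic description.

### 1.2 Contributions

*(i)* In Section 4 we treat boundaries contained in the zero set of a polynomial of degree $k$. The estimator requires one eigenvector and one linear system. Its error is linear in the error of the empirical moments, with a constant that is free of $d$ and of any eigenvalue gap (Theorem 3). For fixed $k$, this gives $d^{O(k)}/\varepsilon^2$ time and samples for all Gaussians, and for regression with log-concave covariates (Corollary 4). The two previously known Gaussian cases, halfspaces and boxes, are included, the latter with a polynomial dependence on a condition number.

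*(ii)* We show that $d^{\Omega(k)}$ samples are necessary, even for constant accuracy and unlimited computation (Theorem 5). For fixed $k\ge4$, the running time in (i) is thus polynomial in the minimal sample size.

*(iii)* In Section 5 we treat arbitrary convex sets, and replace the exponent $\mathrm{poly}(1/\varepsilon)$ by a power of $\log(d/\varepsilon)$ (Theorem 6). At inverse polynomial accuracy and constant $\int wq$, the time is $\exp(O(\log^4d))$ for polytopes with polynomially many facets and $\exp(O(\sqrt d\log^3d))$ for all convex sets.

Section 2 fixes notation and Section 3 constructs the weights used in the analysis. Proofs are in Section 7, and auxiliary lemmas are in the appendix.

## 2. Definitions & Notation

$\mathcal P_j$ is the space of polynomials of degree at most $j$ on $\mathbb R^d$. Its dimension is $N_j\le(d+1)^j$. Expectation under $p_0$ is $\mathbb E$, and the sample average is $\hat{\mathbb E}$. We write $\|g\|$ and $\|g\|_q$ for the norms of $L^2(p_0)$ and $L^2(q)$, and set $\langle g,h\rangle_n=\hat{\mathbb E}[gh]$, with norm $\|g\|_n$.

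For a nonzero $v\in\mathbb R^d$, $\partial$ denotes the derivative in direction $v$. The tensor of $j$-th derivatives is $\nabla^ju$, and $|\nabla^ju|$ is the Euclidean norm of its entries. Total variation distance is $\mathrm{TV}$.

The letters $C,c$ denote positive absolute constants. $K_j$ denotes a quantity of the form $(Cj/\alpha)^{Cj}$, with $\alpha$ as in (A) below. These may change from line to line. Running time counts arithmetic operations.

We say that the sample satisfies $\mathrm M(j,\eta)$ if, for all $g,h\in\mathcal P_j$,
$$\big|\hat{\mathbb E}[gh]-\mathbb E[gh]\big|\le\eta\|g\|\|h\|,\qquad \big|\hat{\mathbb E}|g|-\mathbb E|g|\big|\le\eta\|g\|.$$
For $\eta\le1/2$ this implies $\frac12\|g\|^2\le\|g\|_n^2\le2\|g\|^2$ on $\mathcal P_j$.

## 3. Weights that Remove the Boundary Term

We use the following assumptions.

**(A)** $q$ is a log-concave density and $\int wq\ge\alpha>0$.

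**(B)** There is $s\in\mathcal P_\ell$, $\ell\ge1$, such that $q$ is continuously differentiable along each line parallel to $v$, with $\partial q=sq$.

**(C)** There is a nonzero $P\in\mathcal P_k$, $k\ge1$, with $P\ge0$ on $\{w>0\}$ and the following property. On almost every line parallel to $v$, $w$ is constant on each interval that contains no zero of $P$.

**Example.** A Gaussian satisfies (B) in every direction with $\ell=1$. If $S=\{P_1\ge0,\dots,P_m\ge0\}$ for nonzero polynomials $P_i$, then (C) holds in every direction with $P=\prod_iP_i$. For an arbitrary Boolean combination of these inequalities, take $P=\prod_iP_i^2$. Factors that are constant in direction $v$ can be omitted. Hence (C) holds in the coordinate directions for any polyhedron in which each variable occurs in at most $k$ constraints, and for a box with $k=2$.

**Proposition 1.** *Under (A)–(C), $\mathbb E[\partial(Pg)+sPg]=0$ for every polynomial $g$.*

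For a general convex set, no polynomial of low degree vanishes on the boundary, and a smooth function takes the place of $P$. For convex $S$ we put $\Gamma=d^{1/4}$. If $S$ is an intersection of at most $m$ halfspaces, we put $\Gamma=\min\{d^{1/4},\sqrt{\log(em)}\}$.

**Proposition 2.** *Let $\gamma=N(0,I_d)$, let $S$ be closed and convex with nonempty interior, and let $\beta\in(0,1)$ and $r\in\mathbb N$. There is a $C^r$ function $\psi:\mathbb R^d\to[0,1]$ that vanishes outside $S$ and satisfies*
$$\gamma(S\cap\{\psi\ne1\})\le\beta,\qquad|\nabla^j\psi|\le(Cr\Gamma/\beta)^j\quad(0\le j\le r).$$

Neither $P$ nor $\psi$ is available to the estimators.

## 4. Estimation of $q$: Algebraic Case

Put $D=2k+\ell$. For $R\in\mathcal P_k$, let $TR$ minimize $\frac12\hat{\mathbb E}g^2+\hat{\mathbb E}[\partial(Rg)]$ over $g\in\mathcal P_D$. Equivalently,
$$\langle TR,g\rangle_n=-\hat{\mathbb E}[\partial(Rg)]\qquad\text{for all }g\in\mathcal P_D.\tag{3}$$
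If $R$ vanishes on the boundary, then $TR$ is the score matching estimate of $Rs$, which has degree at most $k+\ell$. This suggests choosing $R$ so that $TR$ has almost no component of higher degree. Let $\Pi$ be the orthogonal projection of $\mathcal P_D$ onto $\mathcal P_{k+\ell}$ for $\langle\cdot,\cdot\rangle_n$, and define
$$\hat R\in\arg\min_{R\in\mathcal P_k,\ \|R\|_n=1}\|(I-\Pi)TR\|_n,\qquad \hat s=\arg\min_{t\in\mathcal P_\ell}\ \tfrac12\hat{\mathbb E}[\hat R^2t^2]+\hat{\mathbb E}[\partial(\hat R^2t)].\tag{4}$$
The first step is a symmetric eigenvalue problem. The second is the empirical version of (2) and is a linear system. Together they take $n(d+1)^{O(D)}$ operations.

### 4.1 Stability and Rate of Convergence

**Theorem 3.** *Suppose (A)–(C) hold.*

*(i) If the sample satisfies $\mathrm M(D,\eta)$ with $\eta\le1/K_D$, then every solution of (4) satisfies*
$$\|\hat s-s\|_q\le K_D\,\eta\,\|s\|_q.$$

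*(ii) Let $\varepsilon\in(0,1)$ and $n\ge K_DN_D^2/\varepsilon^2$. With probability at least $0.9$, $\|\hat s-s\|_q\le\varepsilon\|s\|_q$ simultaneously for all directions $v$ that satisfy (B) and (C).*

**Remark.** *(i)* The error is measured under the untruncated density $q$, so the bound also covers the region where nothing is observed.

*(ii)* We do not claim that $\hat R$ is close to $P$. This can fail, for instance when $S$ has a face far in the tail of $q$. The proof shows that every near-minimizer is an adequate weight, so an approximate eigenvector also suffices.

**Corollary 4.** *Suppose (A) holds and $\varepsilon\in(0,1)$. In each case below, the estimate is computed in $n(d+2)^{O(k)}$ operations and the bound holds with probability at least $0.9$.*

*(i) Let $q=N(\mu,\Sigma)$, and let (C) hold in every direction. If $n\ge K_k(d+1)^{4k+3}/\varepsilon^2$, we obtain a Gaussian $\hat q$ with $\mathrm{TV}(\hat q,q)\le\varepsilon$.*

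*(ii) If (C) holds only in the coordinate directions, the same is true with $n$ multiplied by $\kappa^2$. Here $\kappa^{-2}$ is the least eigenvalue of $\Sigma^{-1}$ after rescaling it to have unit diagonal.*

*(iii) Let $q$ be the density of $(x,y)\in\mathbb R^{d+1}$, where $x$ has an unknown log-concave density and $y=f(x)+\sigma\xi$, with $f$ affine and $\xi\sim N(0,1)$ independent of $x$. Let (C) hold in the direction of $y$. If $n\ge K_k(d+2)^{4k+2}/\varepsilon^2$, we obtain $\hat f,\hat\sigma$ with $\|\hat f-f\|_q\le\varepsilon\sigma$ and $|\sigma^2/\hat\sigma^2-1|\le\varepsilon$.*

Part (i) places no condition on $\mu$ or on the positive definite matrix $\Sigma$. In part (iii), the boundaries for $y$ may depend on $x$, and $w$ may contain an arbitrary factor that depends on $x$ alone.

### 4.2 Dependence on the Degree

The factor $\varepsilon^{-2}$ is necessary even without truncation. The next result shows that the exponent of $d$ must grow linearly with $k$.

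**Theorem 5.** *Let $k\ge4$, $d\ge2$ and $j=\lfloor k/2\rfloor-1$. Suppose an estimator achieves $\mathrm{TV}(\hat q,q)\le0.1$ with probability at least $0.9$, for every Gaussian $q$ and every $S=\{P\ge0\}$ with $P\in\mathcal P_k$ and $q(S)\ge1/4$. Then $n\ge c\,((d-1)/k)^{j/2}$.*

Random polynomial truncations were used by De et al. (2024) to bound the cost of detecting truncation of a known distribution. Our construction makes a truncated Gaussian imitate a different Gaussian.

## 5. Estimation of $q$: Convex Case

Let $q=N(\mu,\Sigma)$ and $w=\mathbf 1_S$, with $S$ convex and $q(S)\ge\alpha$. We assume that $\alpha$ and $\Gamma$ are known.

A polynomial weight now vanishes on the boundary only approximately. The approximation error decays too slowly to offset the constant $K_D$ in Theorem 3, so we control $R$ and $Q$ by a Sobolev penalty instead.

First change coordinates so that the sample covariance is the identity. Let $A=(C/\alpha)^C$ be as in Lemma A.3(i), and let $c_0$ be a small absolute constant. Put
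$$r=\Big\lceil C\log\frac{2d}{\alpha\varepsilon}\Big\rceil,\qquad B=r\Gamma(C/\alpha)^C,\qquad\Lambda=2A^2B,\qquad D=\lceil128A^4\Lambda^2\rceil.$$
The constants are fixed in the proof, the one in $r$ last. For each coordinate direction, and for $R,Q\in\mathcal P_D$, define
$$\mathcal D(R,Q)=\sup_{0\ne g\in\mathcal P_D}\frac{\hat{\mathbb E}[\partial(Rg)+Qg]}{(\hat{\mathbb E}[g^2+(\partial g)^2])^{1/2}},$$
$$J(R,Q)=4^r\mathcal D(R,Q)^2+\frac1{c_0}\hat{\mathbb E}(R-1)^2+\sum_{j=0}^r\Lambda^{-2j-2}\,\hat{\mathbb E}\big[|\nabla^jR|^2+|\nabla^jQ|^2\big].\tag{5}$$
The functional $J$ is quadratic, so its minimizer $(\hat R,\hat Q)$ solves a linear system. We then solve the linear program
$$\hat s\in\arg\min_{t\in\mathcal P_1}\hat{\mathbb E}|\hat Q-\hat Rt|.\tag{6}$$
The $d$ fitted scores determine a Gaussian $\hat q$, as described in Lemma A.3(ii).

**Theorem 6.** *Let $\varepsilon\in(0,1)$. There is a sample size*
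$$n\le\exp\Big((C/\alpha)^C\,\Gamma^2\log^3\frac{2d}{\alpha\varepsilon}\Big)$$
*for which $\mathrm{TV}(\hat q,q)\le\varepsilon$ with probability at least $0.9$. The running time is polynomial in this bound.*

**Remark.** *(i)* The function $\psi$ has to equal $1$ only on a large constant fraction of $S$. Its transition layer therefore has a width independent of $\varepsilon$, and its polynomial approximations converge quickly. An approximation of $\mathbf 1_S$ itself has to resolve a layer of probability $\mathrm{poly}(\varepsilon)$.

*(ii)* We prove $\hat Q\approx\hat Rs$ only on $\{\psi=1\}$. The absolute loss in (6) tolerates arbitrary errors on the small remaining set, as in $\ell_1$ decoding (Candès and Tao, 2005).

## 6. Summary & Discussion

We have shown that a Gaussian can be estimated under unknown truncation without estimating the truncation set. The method takes polynomial time for semialgebraic sets of bounded complexity, quasipolynomial time for polytopes with polynomially many facets, and subexponential time for all convex sets.

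Three questions remain. First, the exponents in Corollary 4 and Theorem 5 differ by a constant factor, and for a single halfspace the specialized method of Liu et al. (2026) needs fewer samples. Second, we prove no lower bound matching Theorem 6. Its exponent also contains $\log d$, so it need not improve on earlier bounds when $\varepsilon$ is a constant. Third, we estimate $q$ and not $S$, and it would be of interest to know when $S$ can be recovered at a comparable cost.

## 7. Proofs

### 7.1 Proof of Proposition 1

A log-concave density has finite moments of all orders. By Fubini's theorem, on almost every line parallel to $v$, the function $U=Pgq$ and its derivative $\partial U=(\partial(Pg)+sPg)q$ are integrable. Hence $U$ tends to zero at both ends of such a line.

On almost every line, $P$ has finitely many zeros, and they split the line into intervals. On each interval $w$ is constant, and $U$ vanishes at both endpoints. So $w\,\partial U$ integrates to zero on each interval. Summing over intervals and integrating over lines proves the claim. ∎

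### 7.2 Proof of Proposition 2

We use three known facts about the Gaussian surface area $\mathrm{per}(S)$ of a convex set.

- $\mathrm{per}(S)\le4d^{1/4}$ (Ball, 1993).
- $\mathrm{per}(S)\le\sqrt{2\log m}+2$ for an intersection of $m$ halfspaces (Nazarov; see Klivans et al., 2008). Integrating over parallel polytopes shows that the points of such a set within distance $\tau$ of its boundary have $\gamma$-measure at most $\tau(\sqrt{2\log m}+2)$.
- If $X,Y$ are jointly Gaussian standard vectors with cross-covariance $\cos\theta\,I$, then $\Pr(X\in S,Y\notin S)\le\theta\,\mathrm{per}(S)/\sqrt{2\pi}$ (Ledoux, 1994).

Let $X,Z\sim\gamma$ be independent. Fix $0<\sigma\le1/\Gamma$ and put $F(x)=\Pr(x+\sigma Z\in S)$. By the separation theorem, $F\le1/2$ outside $S$.

Put $\rho=(1+\sigma^2)^{-1/2}$ and $Y=\rho(X+\sigma Z)$. The angle between $X$ and $Y$ is $\arctan\sigma\le\sigma$, so
$$\int_S(1-F)\,d\gamma=\Pr(X\in S,\ Y\notin\rho S)\le C\sigma\Gamma+\gamma(S\setminus\rho S).\tag{7}$$
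Write $S$ as an intersection of halfspaces $\{a\cdot x\le b\}$ with $|a|=1$. Let $S_0$ be the intersection of those with $b\ge0$. A halfspace with $b<0$ is contained in its image under multiplication by $\rho$. Thus $S\setminus\rho S\subset S_0\setminus\rho S_0$. Also $\rho S_0\subset S_0$, so by (14),
$$\gamma(S_0\setminus\rho S_0)\le\mathrm{TV}\big(N(0,I),N(0,(1+\sigma^2)I)\big)\le2\sigma^2\sqrt d.$$
This is at most $2\sigma\Gamma$ when $\Gamma=d^{1/4}$.

When $\Gamma=\sqrt{\log(em)}$, put $h=2\sqrt{\log(em/\sigma)}$. A point of $S_0\setminus\rho S_0$ satisfies $\rho b<a\cdot x\le b$ for some constraint. The constraints with $b>h$ contribute measure at most $me^{-h^2/4}\le\sigma$. For the others, the point lies within $\sigma^2h$ of the boundary of $S_0$, which contributes at most $C\sigma^2h\Gamma$. Since $\sigma h\le C$, the right side of (7) is at most $C\sigma\Gamma$ in both cases.

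Take $\sigma=c\beta/\Gamma$. Markov's inequality gives $\gamma(S\cap\{F<3/4\})\le\beta$.

Let $\chi$ be the convolution of $\mathbf 1_{[5/8,\infty)}$ with $r+1$ centered uniform densities of width $1/(4r+4)$. Then $\chi$ is $C^r$, equals $0$ below $1/2$ and $1$ above $3/4$, and satisfies $|\chi^{(j)}|\le(Cr)^j$ for $j\le r$. Set $\psi=\chi(F)$. It remains to bound its derivatives.

We have $\nabla^jF(x)=\sigma^{-j}E[\mathbf 1_S(x+\sigma Z)\mathrm{He}_j(Z)]$, where $\mathrm{He}_j$ is the Hermite tensor. Bessel's inequality gives $|\nabla^jF|\le\sqrt{j!}\,\sigma^{-j}$. By Faà di Bruno's formula, with $\pi$ ranging over the partitions of $\{1,\dots,j\}$,
$$|\nabla^j\psi|\le\sigma^{-j}\sum_\pi(Cr)^{|\pi|}\prod_{I\in\pi}|I|!\le\sigma^{-j}(Cr+2j)^j.$$
For the last step, insert the elements one at a time. A new block multiplies the weight by $Cr$, and joining a block $I$ multiplies it by $|I|+1\le2|I|$. ∎

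### 7.3 Proof of Theorem 3

Write $K=K_D$. We use Lemma A.1, and the equivalence of $\|\cdot\|_n$ and $\|\cdot\|$ on $\mathcal P_D$, throughout. Scale $P$ so that $\|P\|_n=1$.

*Step 1.* For $g\in\mathcal P_D$, (3) and Proposition 1 give
$$\langle Ps-TP,g\rangle_n=(\hat{\mathbb E}-\mathbb E)\big[(\partial P)g+P\,\partial g+(Ps)g\big].$$
Each term is a product of two elements of $\mathcal P_D$, so the right side is at most $K\eta\|s\|\|g\|$. Hence
$$\|TP-Ps\|_n\le K\eta\|s\|.\tag{8}$$
Put $\hat Q=\Pi T\hat R$. Since $Ps\in\mathcal P_{k+\ell}$, the minimality of $\hat R$ yields
$$\|T\hat R-\hat Q\|_n\le\|(I-\Pi)TP\|_n\le K\eta\|s\|.\tag{9}$$

*Step 2.* Let $H=\hat Q-\hat Rs\in\mathcal P_{k+\ell}$. Both $PH$ and $\hat RH$ lie in $\mathcal P_D$. Applying (3) twice,
$$\langle T\hat R-\hat Rs,PH\rangle_n=-\hat{\mathbb E}[\partial(\hat RPH)+s\hat RPH]=\langle TP-Ps,\hat RH\rangle_n.$$
Therefore, by (8) and (9),
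$$\langle H,PH\rangle_n=\langle\hat Q-T\hat R,PH\rangle_n+\langle TP-Ps,\hat RH\rangle_n\le K\eta\|s\|\|H\|.$$
On the other hand, $P\ge0$ almost surely under $p_0$, so Lemma A.1(ii) gives $\mathbb E[PH^2]\ge\|H\|^2/K$. If $\eta$ is below a sufficiently small $1/K$, then
$$\langle H,PH\rangle_n\ge\mathbb E[PH^2]-\eta\|H\|\|PH\|\ge\|H\|^2/K.$$
We conclude that $\|H\|\le K\eta\|s\|$.

*Step 3.* For $t\in\mathcal P_\ell$ we have $\hat Rt\in\mathcal P_{k+\ell}$. The normal equations for $\hat s$ therefore read
$$\langle\hat R\hat s,\hat Rt\rangle_n=-\hat{\mathbb E}[\partial(\hat R\cdot\hat Rt)]=\langle T\hat R,\hat Rt\rangle_n=\langle\hat Q,\hat Rt\rangle_n.$$
Subtracting $\langle\hat Rs,\hat Rt\rangle_n$ and taking $t=\hat s-s$ gives $\|\hat R(\hat s-s)\|_n\le\|H\|_n$. By Lemma A.1(ii) and $\|\hat R\|_n=1$, we get $\|\hat s-s\|\le K\|H\|\le K\eta\|s\|$. Lemma A.1(i) converts both norms to $\|\cdot\|_q$, which proves (i).

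Part (ii) follows from Lemma A.2, because $\mathrm M(D,\eta)$ does not involve $v$. ∎

### 7.4 Proof of Corollary 4

Here $\ell=1$ and $D=2k+1$.

For (ii), apply Theorem 3(ii) to the $d$ coordinate directions with accuracy $c\varepsilon/(\kappa\sqrt d)$, and use Lemma A.3(ii).

For (i), first make the sample covariance the identity. By Lemma A.3(i), $\kappa\le A^2$ in the new coordinates. The new directions depend on the data, which is allowed because Theorem 3 holds for all directions simultaneously.

For (iii), $q$ is log-concave, and (B) holds with $s=-(y-f(x))/\sigma^2$ and $\|s\|_q=1/\sigma$. Write $\hat s=-ay+b(x)$, and put $\hat\sigma^2=1/a$ and $\hat f=b/a$. Then
$$\hat s-s=-(a-\sigma^{-2})\sigma\xi+(b-af)(x),$$
and the two terms are orthogonal in $L^2(q)$. Theorem 3(ii) with accuracy $\varepsilon/2$ gives $|a\sigma^2-1|\le\varepsilon/2$ and $\|b-af\|_q\le\varepsilon/(2\sigma)$. Both claims follow. ∎

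### 7.5 Proof of Theorem 5

Write $x=(t,z)\in\mathbb R\times\mathbb R^{d-1}$. Let $q_0=N(0,I)$ and $q_1=N(0,\mathrm{diag}(4,1,\dots,1))$. The event $|t|\le1.36$ shows that $\mathrm{TV}(q_0,q_1)>0.3$.

Let $\Xi_1,\Xi_2$ be independent tensors of order $j$ with i.i.d. $N(0,1)$ entries. Put $G_i(z)=\langle\Xi_i,z^{\otimes j}\rangle$ and
$$S=\big\{G_1(z)^2+G_2(z)^2-\tfrac34t^2|z|^{2j}\ge0\big\}.$$
The defining polynomial has degree at most $2j+2\le k$.

Draw $M=2000n$ independent points $(t_a,z_a)$ from $q_1$, and accept those in $S$. Point $a$ is accepted when $g_{1a}^2+g_{2a}^2\ge\frac34t_a^2$, where $g_{ia}=G_i(z_a)/|z_a|^j$. Given the points, $g_1$ and $g_2$ are independent $N(0,V)$ vectors, with $V_{ab}=(z_a\cdot z_b/(|z_a||z_b|))^j$. Call this the real experiment. The ideal experiment is the same with $V$ replaced by $I$.

For $a\ne b$ we have $EV_{ab}^2\le(2j-1)!!/(d-1)^j\le(k/(d-1))^j$. By (14), the two experiments are within total variation distance
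$$4E\|V-I\|_F\le4M(k/(d-1))^{j/2}.\tag{10}$$

Let $\mathcal E$ be the event that at least $0.4M$ points are accepted and the estimator, applied to the first $n$ of them, is within $0.1$ of $q_0$.

In the ideal experiment, points are accepted independently with probability $e^{-3t^2/8}$, and $q_1(x)e^{-3t^2/8}=\frac12q_0(x)$. So the accepted points are i.i.d. from $q_0$ and their number is $\mathrm{Bin}(M,1/2)$. The guarantee for the untruncated $q_0$, together with Chebyshev's inequality, gives $\Pr(\mathcal E)\ge0.9-25/M\ge0.88$.

In the real experiment, condition on $S$. If $q_1(S)\ge1/4$, the estimator is within $0.1$ of $q_1$ with probability at least $0.9$, so $\mathcal E$ has probability at most $0.1$. If $q_1(S)<1/4$, Chebyshev's inequality for the number of accepted points bounds this probability by $0.01$.

Hence the right side of (10) is at least $0.78$, which is the claim. ∎

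### 7.6 Proof of Theorem 6

Suppose the sample satisfies $\mathrm M(D+1,\eta)$ with $\eta=4^{-r}/K_{D+1}$, where $K_{D+1}$ is sufficiently large. By Lemma A.2, this has probability at least $0.9$ for some $n\le(CDd/\alpha)^{CD}$. Since $D\le(C/\alpha)^C\Gamma^2r^2$ and $\log(CDd/\alpha)\le Cr$, this $n$ obeys the stated bound. The rest of the argument is deterministic.

In the new coordinates, $A^{-2}I\preceq\Sigma\preceq A^2I$. Fix a coordinate direction. Then $1/A\le\|s\|_q\le A$ and $|\nabla s|\le A^2$.

The density $p_0$ is itself log-concave. Lemma A.1, applied to $p_0$ with no truncation, gives an absolute constant $c_*\in(0,1]$ such that $\mathbb E|u|\ge c_*\|u\|$ for $u\in\mathcal P_1$. Set $c_0=(c_*/32)^2$.

Since $\Lambda\le rd^{1/4}(C/\alpha)^C$, the constant in $r$ can be chosen so that $2^r$ exceeds any prescribed fixed power of $\Lambda d/\varepsilon$. We use this repeatedly.

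*Step 1: the cutoff.* Apply Proposition 2 in coordinates where $q$ is standard, with $\beta=c_0\alpha/2$, to the set
$$\overline S\cap\big\{|s|\le(2/(c_0\alpha))^{1/2}\|s\|_q\big\}.$$
The slab adds two facets and, by Chebyshev's inequality, removes $q$-measure at most $c_0\alpha/2$. Returning to our coordinates multiplies $j$-th derivatives by at most $A^j$.

For a suitable constant in $B$, we obtain $\psi$ that vanishes outside $\overline S$ and satisfies
$$p_0(\psi\ne1)\le c_0,\qquad|\nabla^j\psi|\le B^j,\qquad|\nabla^j(\psi s)|\le B^{j+1}\quad(0\le j\le r).$$
Integration by parts over $\mathbb R^d$ gives, for every polynomial $U$,
$$\mathbb E[\partial(\psi U)+s\psi U]=0.\tag{11}$$

Let $u_D$ denote the $L^2(q)$ projection of $u$ onto $\mathcal P_D$. By Lemma A.4 and $(2/D)^{1/2}\le1/(8A^2\Lambda)$,
$$\|\nabla^ru\|_q\le L(2\Lambda)^r\quad\Longrightarrow\quad\|u-u_D\|_q,\ \|\nabla(u-u_D)\|_q\le4\Lambda^2L\,4^{-r}.\tag{12}$$
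We also use $\|u\mathbf 1_S\|_q\le\|u\|\le\alpha^{-1/2}\|u\|_q$, which holds for every $u$.

*Step 2: the minimum of $J$ is small.* Put $R^*=\psi_D$ and $Q^*=(\psi s)_D$. Lemma A.4 gives
$$\|\nabla^jR^*\|,\ \|\nabla^jQ^*\|\le\alpha^{-1/2}B(A^2B)^j.$$
As $\Lambda=2A^2B$ and $A\ge2/\alpha$, the last term of (5) is at most $1$ at $(R^*,Q^*)$.

By (12), $\|R^*-1\|\le\sqrt{c_0}+\Lambda^C4^{-r}\le2\sqrt{c_0}$. So the middle term of (5) is at most $8$.

By (11) and (12), for $g\in\mathcal P_D$,
$$\big|\mathbb E[\partial(R^*g)+Q^*g]\big|=\big|\mathbb E[\partial((R^*-\psi)g)+(Q^*-\psi s)g]\big|\le\Lambda^C4^{-r}(\|g\|+\|\partial g\|).$$
Replacing $\mathbb E$ by $\hat{\mathbb E}$ on the left adds at most $\eta\Lambda^C(\|g\|+\|\partial g\|)$. Thus $\mathcal D(R^*,Q^*)\le\Lambda^C4^{-r}\le2^{-r}$.

It follows that $J(\hat R,\hat Q)\le J(R^*,Q^*)\le10$. Consequently, for $0\le j\le r$,
$$\mathcal D(\hat R,\hat Q)\le4\cdot2^{-r},\qquad\|\hat R-1\|^2\le20c_0,\qquad\|\nabla^j\hat R\|,\ \|\nabla^j\hat Q\|\le5\Lambda^{j+1}.\tag{13}$$

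*Step 3: $\hat Q$ is close to $\hat Rs$ where $\psi=1$.* Let $H=\hat Q-\hat Rs$, so that $\psi H=\psi\hat Q-(\psi s)\hat R$. The derivatives of $\psi$ vanish outside $\overline S$. So Leibniz's rule and (13) give
$$\|\nabla^j(\psi H)\|_q\le10\Lambda^2(2\Lambda)^j\qquad(0\le j\le r).$$
Put $g=(\psi H)_D$ and $e=\psi H-g$. By (12),
$$\|e\|+\|\partial e\|\le\Lambda^C4^{-r},\qquad\|g\|+\|\partial g\|\le\Lambda^C.$$
Using (11) with $U=\hat RH$,
$$\mathbb E[\psi H^2]=\mathbb E[\partial(\hat R\psi H)+\hat Q\psi H]=\mathbb E[\partial(\hat Rg)+\hat Qg]+\mathbb E[\partial(\hat Re)+\hat Qe].$$
The first term on the right is at most $\Lambda^C(\mathcal D(\hat R,\hat Q)+\eta)$. The second is at most $\Lambda^C4^{-r}$, by (13) and the Cauchy–Schwarz inequality. Hence
$$\mathbb E[\psi H^2]\le\Lambda^C2^{-r}.$$

*Step 4: recovery of $s$.* Let $u=\hat s-s$ and $G=\{\psi=1\}$. By (6), $\hat{\mathbb E}|H-\hat Ru|\le\hat{\mathbb E}|H|$. Both polynomials lie in $\mathcal P_{D+1}$, so
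$$\mathbb E|H-\hat Ru|-\mathbb E|H|\le\eta(2\|H\|+\|\hat Ru\|).$$
The difference $|H-\hat Ru|-|H|$ is at least $|\hat Ru|-2|H|$ on $G$, and at least $-|\hat Ru|$ elsewhere. Therefore
$$\mathbb E|\hat Ru|-2\mathbb E[|\hat Ru|\mathbf 1_{G^c}]\le2(\mathbb E[\psi H^2])^{1/2}+\eta(2\|H\|+\|\hat Ru\|).$$
By Cauchy–Schwarz and (13), the left side is at least
$$\mathbb E|u|-\big(3\|\hat R-1\|+2p_0(G^c)^{1/2}\big)\|u\|\ge(c_*-16\sqrt{c_0})\|u\|=\tfrac12c_*\|u\|.$$
By Lemma A.1(i), $\|H\|\le K_{D+1}\Lambda^C$ and $\|\hat Ru\|\le K_{D+1}\|u\|$. The choice of $\eta$ now gives $\|u\|\le\Lambda^C2^{-r/2}$, and hence $\|\hat s-s\|_q\le\Lambda^C2^{-r/2}\|s\|_q$.

This holds in each coordinate direction. Lemma A.3 yields $\mathrm{TV}(\hat q,q)\le\sqrt d\,\Lambda^C2^{-r/2}\le\varepsilon$. All linear systems and linear programs have size polynomial in $n$ and $(d+1)^D$, which gives the running time. ∎

## Appendix A. Technical Results

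**Lemma A.1.** *Suppose (A) holds, $j\ge1$ and $f,g,h\in\mathcal P_j$.*

*(i) The quantities $\mathbb E|g|$, $\|g\|$, $\|g\|_q$, $\|g\|_{L^4(p_0)}$ and $\|g\|_{L^4(q)}$ agree up to a factor $K_j$. In particular, $\|gh\|$ and $\|gh\|_q$ are at most $K_j\|g\|\|h\|$.*

*(ii) $\mathbb E|fgh|\ge\|f\|\|g\|\|h\|/K_j$.*

*(iii) If (B) holds and $j\ge\ell$, then $\|\partial g\|\le K_j\|s\|\|g\|$.*

*Proof.* Theorem 8 of Carbery and Wright (2001) implies that, for log-concave $q$, nonzero $g\in\mathcal P_j$ and $t>0$,
$$q\big(|g|\le t\|g\|_{L^4(q)}\big)\le Cj\,t^{1/j}.$$
Since $p_0\le q/\alpha$, this event has $p_0$-probability at most $1/6$ when $t=(\alpha/(6Cj))^j$. A union bound over $f,g,h$ gives
$$\mathbb E|fgh|\ge\tfrac12t^3\|f\|_{L^4(q)}\|g\|_{L^4(q)}\|h\|_{L^4(q)}.$$
Take $f=h=1$, and combine this with Hölder's inequality and $p_0\le q/\alpha$. This proves (i), and (ii) follows.

For (iii), let $b_i=\sup_{0\ne g\in\mathcal P_i}\|\partial g\|_q/\|g\|_q$, so that $b_0=0$. Proposition 1 with $w=P=1$, applied to $g\,\partial g$, gives for $g\in\mathcal P_i$ and $i\le j$
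$$\|\partial g\|_q^2=-\int g\,(\partial^2g+s\,\partial g)\,q\le\|g\|_q\,(b_{i-1}+K_j\|s\|)\,\|\partial g\|_q.$$
Hence $b_j\le jK_j\|s\|$, and (iii) follows from (i). ∎

**Lemma A.2.** *Under (A), if $n\ge K_jN_j^2/\eta^2$, then $\mathrm M(j,\eta)$ holds with probability at least $0.9$.*

*Proof.* Let $\hat G$ be the empirical Gram matrix of an $L^2(p_0)$-orthonormal basis of $\mathcal P_j$. By Lemma A.1(i), the expectation of $\|\hat G-I\|_F^2$ is at most $K_jN_j^2/n$. By symmetrization and the contraction principle (Ledoux and Talagrand, 1991, Theorem 4.12), the expectation of $\sup_{g\in\mathcal P_j,\|g\|\le1}|(\hat{\mathbb E}-\mathbb E)|g||$ is at most $4\sqrt{N_j/n}$. Apply Markov's inequality to both. ∎

We also use the bound
$$\mathrm{TV}(N(0,V),N(0,I))\le2\|V-I\|_F.\tag{14}$$
It is trivial if $\|V-I\|_F>1/2$. Otherwise it follows from Pinsker's inequality and $x-\log(1+x)\le x^2$ for $|x|\le1/2$.

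**Lemma A.3.** *Let $q=N(\mu,\Sigma)$, and let $\kappa$ be as in Corollary 4(ii).*

*(i) There is $A=(C/\alpha)^C\ge2/\alpha$ with the following property. Under (A) and $\mathrm M(1,1/2)$, in coordinates where the sample covariance is $I$, we have $A^{-2}I\preceq\Sigma\preceq A^2I$ and $\kappa\le A^2$.*

*(ii) Let $s_i=\partial_i\log q$. Suppose affine functions $\hat s_i$ satisfy $\|\hat s_i-s_i\|_q\le\zeta\|s_i\|_q$ for all $i$, with $\kappa\sqrt d\,\zeta\le1/2$. Write $(\hat s_i(x))_{i=1}^d=b-\Theta x$, and put $\hat q=N(\Theta^{-1}b,\,2(\Theta+\Theta^\top)^{-1})$. Then $\mathrm{TV}(\hat q,q)\le C\kappa\sqrt d\,\zeta$.*

*Proof.* Let $\Delta=\mathrm{diag}(\|s_i\|_q)$. We have $\|s_i\|_q^2=(\Sigma^{-1})_{ii}$, so $\kappa=\|\Sigma^{1/2}\Delta\|_{\mathrm{op}}$.

(i) The variance of $a\cdot x$ is the minimum over $t$ of the squared norm of $a\cdot x-t$. The norms $\|\cdot\|_n$ and $\|\cdot\|_q$ agree on $\mathcal P_1$ up to a factor $K_1$. This gives the bound on $\Sigma$, and hence the bound on $\kappa$.

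(ii) Put $W=\Sigma^{1/2}\Theta\Sigma^{1/2}$ and $y=\Sigma^{1/2}(b-\Theta\mu)$. For $x=\mu+\Sigma^{1/2}z$, we have $\Sigma^{1/2}(\hat s_i-s_i)_{i=1}^d=y-(W-I)z$. Taking second moments under $q$,
$$|y|^2+\|W-I\|_F^2\le\kappa^2d\,\zeta^2\le1/4.$$
In the coordinate $z$, $\hat q$ has mean $W^{-1}y$ and precision matrix $(W+W^\top)/2$. The formula for the Kullback–Leibler divergence between Gaussians gives $\mathrm{KL}(q\|\hat q)\le C\kappa^2d\,\zeta^2$. Pinsker's inequality finishes the proof. ∎

**Lemma A.4.** *Let $q=N(\mu,\Sigma)$ with $A^{-2}I\preceq\Sigma\preceq A^2I$. Let $u$ be $C^r$ with polynomially bounded derivatives, and let $u_D$ be its $L^2(q)$ projection onto $\mathcal P_D$, where $D\ge2r$. For $0\le j\le r$,*
$$\|\nabla^ju_D\|_q\le A^{2j}\|\nabla^ju\|_q,\qquad\|\nabla^j(u-u_D)\|_q\le A^{r+j}(2/D)^{(r-j)/2}\|\nabla^ru\|_q.$$

*Proof.* Suppose first that $q$ is standard, and let $u^{(i)}$ be the Hermite component of $u$ of degree $i$. Then
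$$\|\nabla^ju\|_q^2=\sum_ii(i-1)\cdots(i-j+1)\|u^{(i)}\|_q^2.$$
Dropping the terms with $i>D$ gives the first bound with $A=1$. For $i>D$ we have $(i-j)\cdots(i-r+1)\ge(D/2)^{r-j}$, which gives the second. Standardizing the coordinates changes the norm of a $j$-th derivative by a factor of at most $A^j$ in either direction. ∎
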